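\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Var}{\mathbb{V}\mathrm{ar}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\floor}[1]{\lfloor#1\rfloor}
\newcommand{\wt}{\widetilde}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\qq}{\mathsf{q}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\DD}{\mathsf{D}}
\newcommand{\Ga}{\mathrm{Ga}}
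\newcommand{\Be}{\mathrm{Be}}
\DeclareMathOperator{\sch}{sc}

\title{Exact moment asymptotics for integrable directed polymer models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the stationary log-gamma, strict-weak, beta and inverse-beta polymers. For all values of the parameters, we find the exact asymptotics of every central moment of the free energy and every annealed moment of the exit points, with a power-saving error. The constants are moments of the Baik--Rains distribution and of the associated maximizer.

The proof couples each polymer with Brownian last passage percolation. It rests on a deterministic bound for the number of turning points of a ratio of two partition functions. It also shows that all four models converge to the directed landscape.
\end{abstract}

\section{Introduction}

This paper concerns the four integrable polymers on the square lattice: the log-gamma polymer of Sepp\"al\"ainen \cite{S}, the strict-weak polymer of Corwin--Sepp\"al\"ainen--Shen \cite{CSS} and O'Connell--Ortmann \cite{OO}, the beta polymer of Barraquand and Corwin \cite{BC}, and the inverse-beta polymer of Thiery and Le Doussal \cite{TD}. Each has a stationary version, and Chaumont and Noack \cite{CN} placed these in a single framework.

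The order of the stationary fluctuations is well understood. In a characteristic direction the variance of the free energy is of order $N^{2/3}$ \cite{S,CN}. Noack and Sosoe \cite{NS} bounded the $p$th central moment by $CN^{p/3+\epsilon}$, and the $p$th moment of the exit points by $CN^{2p/3+\epsilon}$. Landon and Sosoe \cite{LS} removed the $\epsilon$ by proving tail bounds, of the form $e^{-cs^{3/2}}$ for the free energy. They also report overlapping work of Emrah, Janjigian and Xie. They point out that the lower tail should have exponent $3$, which they proved for the point-to-point O'Connell--Yor polymer in \cite{LS2}.

Limit laws have been obtained one model at a time, starting from Fredholm determinants. Tracy--Widom limits are known for the point-to-point log-gamma \cite{BCR,BCD}, strict-weak \cite{CSS,OO} and beta \cite{BC,OPR} models, while the derivation for the inverse-beta model in \cite{TD} relies on a conjectured formula. Imamura and Sasamoto \cite{IS} obtained the Baik--Rains law for the stationary O'Connell--Yor polymer. Zhang \cite{Z} proved that the log-gamma polymer, scaled around the diagonal, converges to the directed landscape. In that case one can expect to deduce convergence of moments, without a rate, from \cite{Z} and \cite{LS}. For the other three lattice models we know of no earlier proof of a Baik--Rains limit or of convergence to the landscape.

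Here we identify the leading term of every moment, in all four models and for all parameters. This is Theorem \ref{thm: moments}. The underlying approximation fails only with stretched exponential probability, so it also gives the cubic lower tail in a polynomial window.

The only property of the polymers that we use is their stationarity. We compare $n$ rows of the given model with a much smaller number of rows of a second model that has the same stationary measures. The two are coupled by exchanging neighbouring rows. Under this coupling the ratio of the two partition functions, as a function of the starting point, turns at most twice (Proposition \ref{prop: turning}). Together with a law of large numbers over many stationary measures, this forces the ratio to be nearly deterministic. The second model has so few rows that it is close to Brownian last passage percolation, as in \cite{BS,BM}.

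The closest earlier idea is due to Dauvergne and Vir\'ag \cite{DV}. They showed that Brownian environments of different drifts, related by Pitman transforms, converge in probability to a common directed landscape. Their argument uses the limiting landscape and the geometry of many disjoint optimizers. The exchange of rows is a form of the geometric Pitman transform \cite{OY,NY,BFS}. Proposition \ref{prop: turning} is a discrete relative of the bound on zeros of Wronskians in \cite{SSS}, although we prove it directly.

\subsection{The polymer model}\label{sec: model}

The horizontal and vertical edges entering a vertex $z\in\N^2$ carry weights $X_z$ and $h(X_z)$, where the $X_z$ are copies of a random variable $X$. The edges of the horizontal and vertical axes carry copies of $R^1$ and $R^2$. All these copies are independent. The four models are
\begin{equation}\label{eqn: models}
\begin{array}{|l||c|c|c|c|}
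\hline
\text{Model}&X&h(x)&R^1&R^2\\ \hline\hline
\text{IG}&\Ga^{-1}(\mu,\beta)&x&\Ga^{-1}(\mu-\theta,\beta)&\Ga^{-1}(\theta,\beta)\\ \hline
\text{G}&\Ga(\mu,\beta)&1&\Ga(\mu+\theta,\beta)&\Be^{-1}(\theta,\mu)\\ \hline
\text{B}&\Be(\mu,\beta)&1-x&\Be(\mu+\theta,\beta)&\Be^{-1}(\theta,\mu)\\ \hline
\text{IB}&\Be^{-1}(\mu,\beta)&x-1&\Be^{-1}(\mu-\theta,\beta)&\Be^{-1}(\theta,\beta+\mu-\theta)-1\\ \hline
\end{array}
\end{equation}
Here $\Ga(\cdot,\beta)$ is the gamma law of rate $\beta$, $\Be$ is the beta law, and the exponent $-1$ denotes the law of the reciprocal. The parameters $\mu,\theta,\beta$ are positive, with $\theta<\mu$ in IG and IB. The models IG and G are the log-gamma and strict-weak polymers.

The weight of an up-right path is the product of its edge weights. The partition function $Z_{m,n}$ is the total weight of the paths from $(0,0)$ to $(m,n)$. Normalizing the weights gives the quenched measure $Q_{m,n}$. The annealed measure is $P_{m,n}=\E Q_{m,n}$, with expectation $E_{m,n}$. The exit points $t_1$ and $t_2$ are the numbers of steps that the path takes along the horizontal and the vertical axis. We write $\ov Y=Y-\E Y$.

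\subsection{Main results}

Set
\[
V_j:=\Var[\log R^j],\qquad \sigma^3:=\tfrac12\Big(V_2\,\E\big[(\ov{\log R^1})^3\big]+V_1\,\E\big[(\ov{\log R^2})^3\big]\Big).
\]
By \cite[Lemma C.2]{CN}, $\sigma>0$. Let $\cA$ be the Airy$_2$ process, let $\cP(s)=\cA(s)-s^2$, and let $W$ be an independent two-sided standard Brownian motion. Define
\[
\chi_w:=\max_{s\in\R}\big\{\cP(s)+\sqrt2\,W(w+s)\big\},\qquad \Xi:=\operatorname*{argmax}_{s\in\R}\big\{\cP(s)+\sqrt2\,W(s)\big\}.
\]
The law of $\chi_w$ is the centered Baik--Rains distribution with parameter $w$ \cite{BR,CFS}. Throughout, $c_*:=10^{-5}$.

\begin{theorem}\label{thm: moments}
Consider any of the models \eqref{eqn: models}. Let $(m,n)=(m_N,n_N)$ satisfy
\begin{equation}\label{eqn: direction}
|m-NV_2|\le\gamma N^{2/3}\qquad\text{and}\qquad|n-NV_1|\le\gamma N^{2/3}
\end{equation}
for a fixed $\gamma>0$, and put $w:=(mV_1-nV_2)/(2\sigma^2N^{2/3})$. Then for every $p>0$, with $\epsilon_N:=N^{-c_*\min(p,1)}$,
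\begin{align}
\E\big[|\ov{\log Z_{m,n}}|^p\big]&=\sigma^pN^{p/3}\big(\E[|\chi_w|^p]+O(\epsilon_N)\big),\label{eqn: main 1}\\
E_{m,n}[t_1^p]&=(2\sigma^2/V_1)^pN^{2p/3}\big(\E[(w+\Xi)_+^p]+O(\epsilon_N)\big),\label{eqn: main 2}\\
E_{m,n}[t_2^p]&=(2\sigma^2/V_2)^pN^{2p/3}\big(\E[(w+\Xi)_-^p]+O(\epsilon_N)\big).\label{eqn: main 3}
\end{align}
For integer $p$, \eqref{eqn: main 1} also holds without the absolute values. The implicit constants depend only on $\mu,\theta,\beta,\gamma$ and $p$.
\end{theorem}

Condition \eqref{eqn: direction} is the hypothesis of \cite[Theorem 1]{NS}, and it keeps $w$ bounded. We deduce \eqref{eqn: main 1} from a strong approximation.

\begin{theorem}\label{thm: coupling}
Under the hypotheses of Theorem \ref{thm: moments}, there is a coupling for which
\[
\P\left(\left|\frac{\ov{\log Z_{m,n}}}{\sigma N^{1/3}}-\chi_w\right|>N^{-c_*}\right)\le C\exp(-N^{c_*}).
\]
\end{theorem}

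We have $\chi_w\ge\cA(-w)-w^2$, and the GUE Tracy--Widom law satisfies $\log\P(\cA(0)\le-s)\sim-s^3/12$ \cite{BBD}. Hence, for every $\epsilon>0$,
\begin{equation}\label{eqn: lower tail}
\P\big(\ov{\log Z_{m,n}}\le-s\sigma N^{1/3}\big)\le C_\epsilon\, e^{-(\frac1{12}-\epsilon)s^3}\qquad\text{for }0\le s\le N^{c_*/3}.
\end{equation}
We have not tried to optimize $c_*$, and we do not obtain \eqref{eqn: lower tail} in the whole range $s\ll N^{2/3}$.

Our last result is for the models without boundary. Place bulk weights on all of $\Z^2$. For $j<j'$, let $Z(z,j;x,j')$ be the total weight of the paths from $(z,j)$ to $(x,j')$ whose first step is vertical, and let
\[
F(z,j;x,j'):=\log Z(z,j;x,j')-(x-z)\E[\log R^1]-(j'-j)\E[\log R^2].
\]
Put $v:=V_2/V_1$, $\tau_n:=\sigma^3n/V_1$ and $\ell_n:=2\tau_n^{2/3}/V_1$. For $t<t'$ define
\[
\cL_n(s,t;s',t'):=\tau_n^{-1/3}F\big(\floor{vj+\ell_ns},j;\floor{vj'+\ell_ns'},j'\big),\qquad j=\floor{nt},\quad j'=\floor{nt'}.
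\]

\begin{theorem}\label{thm: landscape}
Consider any of the models \eqref{eqn: models}.
\begin{enumerate}
\item[(i)] For each $n$ there is a coupling for which
\[
\P\Big(\sup_{|s|\le n^{c_*}}|\cL_n(s,0;0,1)-\cP(s)|>n^{-c_*}\Big)\le C\exp(-n^{c_*}).
\]
\item[(ii)] As $n\to\infty$, $\cL_n$ converges in law to the directed landscape $\cL$, uniformly on compact subsets of $\{t<t'\}$.
\end{enumerate}
\end{theorem}

In particular the inverse-beta polymer has GUE Tracy--Widom fluctuations, as predicted in \cite{TD}.

\subsection{Outline of the paper}

Section \ref{sec: prelim} sets up the Mellin parametrization and lists the results we quote. In Section \ref{sec: DRP} we derive the exchange of two rows from the down-right property. Section \ref{sec: estimates} contains estimates for the stationary models, including the law of large numbers mentioned above. Section \ref{sec: comparison}, which compares two models, is the core of the argument. In Section \ref{sec: asymptotics} we pass to Brownian last passage percolation and prove Theorems \ref{thm: moments}, \ref{thm: coupling} and \ref{thm: landscape}(i). Theorem \ref{thm: landscape}(ii) is proved in the appendix.

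\section{Preliminaries and notation}\label{sec: prelim}

\subsection{Notation}

The positive constants $C,c$ may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$. The letter $K$ denotes an integer larger than a constant depending on the model. We call an event \emph{likely} if its complement has probability at most $Ce^{-cK}$, with constants independent of $K$ and of the system size. An intersection of $K^C$ likely events is likely.

\subsection{The Mellin transform framework}

Following \cite{CN}, let $m_f(a)$ be the law with density $e^{-A(a)}x^{a-1}f(x)$ on $(0,\infty)$, where $A(a)=\log\int_0^\infty x^{a-1}f(x)\,dx$. The parameter $a$ ranges over an interval $D$. The data for the four models are
\[
\begin{array}{|l||c|c|c|}
\hline
\text{Model}&f(x)&D&\varrho(u)\\ \hline\hline
\text{IG}&e^{-\beta/x}&(-\infty,0)&-u\log\beta\\ \hline
\text{G}&e^{-\beta x}&(0,\infty)&-\log\Gamma(u)\\ \hline
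\text{B}&(1-x)^{\beta-1}\mathbf 1_{\{x<1\}}&(0,\infty)&-\log\Gamma(u)\\ \hline
\text{IB}&(1-1/x)^{\beta-1}\mathbf 1_{\{x>1\}}&(-\infty,0)&\log\Gamma(\beta-u)\\ \hline
\end{array}
\]
We fix one line of the table and fix $\beta$. For $a<u$ in $D$, the \emph{model $(a,u)$} is \eqref{eqn: models} with $\mu=|a|$ and $\theta=u-a$. In it, $X\sim m_f(a)$ and $R^1\sim m_f(u)$. We write $\nu_{a,u}$ for the law of $R^2$. With $B_a(u):=\log\Gamma(u-a)+\varrho(u)$,
\[
\E[(R^1)^\lambda]=e^{A(u+\lambda)-A(u)},\qquad\E[(R^2)^\lambda]=e^{B_a(u-\lambda)-B_a(u)}.
\]
Both laws form exponential families in $u$. The first is stochastically increasing in $u$ and the second is stochastically decreasing. The variables $\log X$ and $\log h(X)$ have exponential tails, locally uniformly in $a$. In each model $h(x)=\alpha+\varepsilon x$ with $\alpha,\varepsilon\in\{-1,0,1\}$.

Define
\[
v_a(u):=\frac{B_a''(u)}{A''(u)},\qquad\kappa_a(u):=-\tfrac12A''(u)\,v_a'(u).
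\]
These are the values of $V_2/V_1$ and $\sigma^3/V_1$ in the model $(a,u)$, so they are positive. The function $B_a(u)+\log(u-a)$ is smooth up to $u=a$. Hence, with $\delta=u-a$, and uniformly for $a<u$ in a compact subset of $D$,
\begin{equation}\label{eqn: delta}
\begin{gathered}
B_a'=-\delta^{-1}+O(1),\qquad B_a''=\delta^{-2}+O(1),\qquad\kappa_a=\delta^{-3}(1+O(\delta)),\\
v_a\asymp\delta^{-2},\qquad-v_a'\asymp\kappa_a\asymp\delta^{-3},\qquad|v_a''|\le C\delta^{-4}.
\end{gathered}
\end{equation}

\subsection{Brownian last passage percolation}\label{sec: BLPP}

For independent two-sided standard Brownian motions $W_i$, let
\[
L(t,l;t',l'):=\max_{t=t_l\le\dots\le t_{l'}=t'}\ \sum_{i=l+1}^{l'}\big(W_i(t_i)-W_i(t_{i-1})\big),
\]
and let $\cB_k(s,t;s',t')$ denote
\[
k^{-1/3}\Big(L\big(kt+2k^{2/3}s,\floor{kt};kt'+2k^{2/3}s',\floor{kt'}\big)-2k(t'-t)-2k^{2/3}(s'-s)\Big).
\]
We quote three facts from Dauvergne, Ortmann and Vir\'ag \cite{DOV}.
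\begin{enumerate}
\item[(D1)] There is a coupling in which $\cB_k\to\cL$ uniformly on compact subsets of $\{t<t'\}$. The limit is continuous, and $\cL(\cdot,0;0,1)$ has the law of $\cP$.
\item[(D2)] The variable $\sup_s|\cA(s)|/(1+|s|)$ has an exponential tail.
\item[(D3)] For fixed $t<t'$, the largest value of $|s|$ along the maximizing path for $\cB_k(0,t;0,t')$ is tight as $k\to\infty$.
\end{enumerate}
We also use Sakhanenko's uniform version \cite{Sak} of the Koml\'os--Major--Tusn\'ady theorem. Let $\xi_i$ be i.i.d.\ and centered, with variance $V\ge1/C_0$ and $\E e^{|\xi_i|/C_0}\le C_0$. Then there is a coupling with a standard Brownian motion such that
\begin{equation}\label{eqn: KMT}
\P\Big(\max_{i\le n}\big|\xi_1+\dots+\xi_i-\sqrt V\,W(i)\big|>r\Big)\le Cne^{-cr},
\end{equation}
where $C$ and $c$ depend only on $C_0$.

\section{The down-right property}\label{sec: DRP}

Let $\Phi(\rho,x):=\big(x+h(x)\rho,\ x/\rho+h(x)\big)$. For a single square, the down-right property \cite[Proposition 2.3]{CN} says that for $a<b$ in $D$,
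\begin{equation}\label{eqn: burke}
(R,J,X)\sim m_f(b)\otimes\nu_{a,b}\otimes m_f(a)\quad\Longrightarrow\quad\Phi(R/J,X)\overset d=(R,J).
\end{equation}

A \emph{row of type $a$} is an i.i.d.\ sequence $X=(X_i)_{i\in\Z}$ with law $m_f(a)$. Define $\pi_X$ by $\pi_X(0)=1$ and $\pi_X(i)/\pi_X(i-1)=X_i$. The transfer matrix of the row is
\begin{equation}\label{eqn: transfer}
T_X(i,z):=h(X_z)\frac{\pi_X(i)}{\pi_X(z)}\mathbf 1_{\{z\le i\}},\qquad\text{with inverse}\qquad(T_X^{-1}g)(i)=\frac{g(i)-X_ig(i-1)}{h(X_i)}.
\end{equation}
These matrices are lower triangular, so their products involve only finite sums. The dual weights in the next lemma come from \cite{S,CN1}.

\begin{lemma}\label{lemma: exchange}
Let $X$ and $R$ be independent rows of types $a<b$. Then $\wt\pi:=T_X\pi_R$ is finite almost surely. Put $J_i:=\wt\pi(i)/\pi_R(i)$ and $\wt R_i:=\wt\pi(i)/\wt\pi(i-1)$. Then $J_i$ has law $\nu_{a,b}$ and is independent of $(\wt R_l)_{l\le i}$. Moreover, there is a sequence $\wt X$, a function of $(X,R)$, such that
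\[
(\wt X,\wt R)\overset d=(X,R)\qquad\text{and}\qquad T_XT_R=T_{\wt R}T_{\wt X}.
\]
\end{lemma}

\begin{proof}
First take single variables $(R,J,X)$ as in \eqref{eqn: burke}, and let $\rho=R/J$. The identity $h(x+h(x)\rho)=h(x)(1+\varepsilon\rho)$ and \eqref{eqn: burke} show that $1+\varepsilon\rho>0$ almost surely. On this set $\Phi$ is injective, since its coordinates have ratio $\rho$ and the first equals $(1+\varepsilon\rho)x+\alpha\rho$. By \eqref{eqn: burke}, the pair $(\rho,\wt X):=\Phi^{-1}(R,J)$ has the law of $(\rho,X)$. It is independent of $X$. Therefore
\begin{equation}\label{eqn: one site}
\big(\Phi(\rho,X),\wt X\big)\overset d=(R,J,X).
\end{equation}

Now consider rows. The series $J_i=\sum_{z\le i}h(X_z)\prod_{z<l\le i}X_l/R_l$ converges because $A'(a)<A'(b)$. With $\rho_i:=R_i/J_{i-1}$ we have $(\wt R_i,J_i)=\Phi(\rho_i,X_i)$. Start this recursion at a site $-l$ from an independent $\nu_{a,b}$ variable. By \eqref{eqn: burke} its value at $i$ has law $\nu_{a,b}$, and this value converges in probability to $J_i$ as $l\to\infty$. So $J_i\sim\nu_{a,b}$. Define $\wt X_i$ by $(R_i,J_{i-1})=\Phi(\rho_i,\wt X_i)$. Applying \eqref{eqn: one site} at successive sites gives all the distributional claims.

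It remains to show that $T_R^{-1}T_X^{-1}=T_{\wt X}^{-1}T_{\wt R}^{-1}$. In row $i$, the left side is supported on columns $i-2,i-1,i$. Its entries in columns $i$ and $i-2$ are
\[
\frac1{h(R_i)h(X_i)}\qquad\text{and}\qquad\frac{R_i}{h(R_i)}\,\frac{X_{i-1}}{h(X_{i-1})}.
\]
For the right side, replace $(R,X)$ by $(\wt X,\wt R)$. The definitions give
\[
\frac{h(\wt R_i)}{h(X_i)}=\frac{h(R_i)}{h(\wt X_i)}=1+\varepsilon\rho_i,\quad
\frac{\wt X_i}{h(\wt X_i)}=\Big(1-\frac\alpha{J_{i-1}}\Big)\frac{R_i}{h(R_i)},\quad
\frac{X_i}{h(X_i)}=\Big(1-\frac\alpha{J_i}\Big)\frac{\wt R_i}{h(\wt R_i)}.
\]
So these two entries agree. Both matrices annihilate the positive vector $\wt\pi$, so the entries in column $i-1$ agree as well.
\end{proof}

\subsection{Consequences of the down-right property}

Let $X^1,X^2,\dots$ be independent rows of type $a$, with $X^j_i$ placed at the vertex $(i,j)$. Then $Z(z,j;x,j')=(T_{X^{j'}}\cdots T_{X^{j+1}})(x,z)$. A \emph{profile of type $u$} is a function $g=\pi_U$, where $U$ is a row of type $u$. For an independent profile of type $u>a$, set $Z^u(\cdot,0):=g$ and
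\[
Z^u(x,n):=\sum_zg(z)Z(z,0;x,n).
\]
This is a sum over sequences $z_0\le\dots\le z_n=x$, where $z_j$ is the last site of the path on level $j$. Let $Q^u_{x,n}$ and $P^u_{x,n}$ be the quenched and annealed laws of this sequence. We record three properties.

\begin{enumerate}
\item[(S1)] By Lemma \ref{lemma: exchange}, the horizontal ratios of $Z^u$ on level $j$ form a row of type $u$, independent of the higher rows. So $Z^u(z+\cdot,j+\cdot)/Z^u(z,j)$ has the law of $Z^u$, and the law of $z_j-x$ under $P^u_{x,n}$ depends only on $n-j$.

\item[(S2)] By the same lemma, the ratios $Z^u(0,j)/Z^u(0,j-1)$ are i.i.d.\ with law $\nu_{a,u}$. They depend only on variables in columns $i\le0$. So for $m,n\ge0$, $Z^u(m,n)$ is the partition function $Z_{m,n}$ of the model $(a,u)$. Decomposing a path at its last visit to column $0$ identifies the exit points: $t_1=(z_0)_+$, and $\{t_2>j\}=\{z_j\le0\}$ for $0\le j<n$. Also, $\E\log Z^u(x,n)=xA'(u)-nB_a'(u)$ for every $x\in\Z$.

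\item[(S3)] Under $Q^u_{x,n}$ the sequence $(z_j)$ is a Markov chain. By \eqref{eqn: transfer}, the law of $z_{j-1}$ given $z_j$ is a fixed measure restricted to $(-\infty,z_j]$ and normalized. The law of $z_j$ given $z_{j-1}$ is a fixed measure restricted to $[z_{j-1},\infty)$ and normalized. So the transitions are stochastically monotone in both directions.
\end{enumerate}

\section{Estimates for the stationary models}\label{sec: estimates}

In this section the constants are uniform for $a<u$ in a compact subset of $D$. In particular $u-a$ may be arbitrarily small. Apart from this uniformity, parts (a) and (c) below follow \cite{EJS,LS}. Part (b) is a chaining argument of the kind used in \cite{BSS}.

\begin{lemma}\label{lemma: a priori}
Let $n\ge1$, $\tau=n\kappa_a(u)$ and $r\ge0$. Each of the following is at most $Ce^{-cr}$:
\begin{enumerate}
\item[(a)] $P^u_{x,n}\big(|z_0-x+nv_a(u)|>r\tau^{2/3}\big)$;
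\item[(b)] $P^u_{x,n}\big(\max_{0\le j\le n}|z_j-x+(n-j)v_a(u)|>r\tau^{2/3}\big)$;
\item[(c)] $\P\big(|\ov{\log Z^u(m,n)}|>r\tau^{1/3}\big)$, provided $m\ge0$ and $|m-nv_a(u)|\le2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r$ is large. For $m\ge0$, let $Z^{u,u'}$ be the partition function at $(m,n)$ with boundary laws $m_f(u)$ and $\nu_{a,u'}$. Write $Z^{u,u'}=Z_1(u)+Z_2(u')$, according to whether $t_1>0$ or $t_2>0$. Couple the boundary weights through their quantiles, so that $Z_1$ is nondecreasing and $Z_2$ is nonincreasing. With $G:=mA-nB_a$, we have the identity of Rains and Emrah--Janjigian--Sepp\"al\"ainen \cite{R,EJS,LS}:
\begin{equation}\label{eqn: EJS}
\E\big[(Z^{u,u'})^{u'-u}\big]=e^{G(u')-G(u)}.
\end{equation}
Indeed, the factor $Z_{m,0}^{u'-u}$ tilts the horizontal boundary to $m_f(u')$ and contributes $e^{m(A(u')-A(u))}$. After the tilt, the vertical ratios in column $m$ are i.i.d.\ with law $\nu_{a,u'}$, and they contribute $e^{n(B_a(u)-B_a(u'))}$.

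By \eqref{eqn: delta}, $\tau\ge c(u-a)^{-3}\ge c$. Let $\lambda=c_0\tau^{-1/3}$, with $c_0$ so small that $\lambda\le\min\{1,(u-a)/4\}$ and $u+3\lambda$ stays in a compact subset of $D$. Then
\begin{equation}\label{eqn: G2}
G''(u')=A''(u')\big(m-nv_a(u)+O(\tau^{2/3})\big)\qquad\text{for }|u'-u|\le2\lambda.
\end{equation}

(a) By the monotonicity of $Z_1$ and $Z_2$,
\[
Q_{m,n}(t_1>0)\le\frac{Z^{u+\lambda,u+2\lambda}}{Z^{u+\lambda,u}},\qquad Q_{m,n}(t_2>0)\le\frac{Z^{u-2\lambda,u-\lambda}}{Z^{u,u-\lambda}}.
\]
A probability is at most its $(\lambda/2)$th power. So the Cauchy--Schwarz inequality and \eqref{eqn: EJS} give
\[
P_{m,n}(t_1>0)^2\le e^{G(u+2\lambda)-2G(u+\lambda)+G(u)},\qquad P_{m,n}(t_2>0)^2\le e^{-G(u)+2G(u-\lambda)-G(u-2\lambda)}.
\]
By \eqref{eqn: G2}, the first bound is at most $Ce^{-cr}$ if $m\le nv_a(u)-r\tau^{2/3}$, and the second is at most $Ce^{-cr}$ if $m\ge nv_a(u)+r\tau^{2/3}$. By (S1) and (S2), the two probabilities are $P^u_{x,n}(z_0>x-m)$ and $P^u_{x,n}(z_0\le x-m)$. Since $z_0\le x$ always, (a) follows.

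(b) Put $\xi_j=\tau^{-2/3}(z_j-x+(n-j)v_a(u))$. For $0\le l\le\lceil\log_2n\rceil$, let
\[
\mathcal D_l=\{\floor{in2^{-l}}:0\le i\le2^l\},\qquad r_l=r\sum_{i=0}^l2^{-i/3}.
\]
Each $j\in\mathcal D_l\setminus\mathcal D_{l-1}$ has some $j'\in\mathcal D_{l-1}$ with $0<j'-j\le3n2^{-l}$. By (S3), the quenched probability of $\{\xi_{j'}\le r_{l-1},\ \xi_j>r_l\}$ is at most that of $\{\xi_j>r_l\}$ for the backward chain started on level $j'$ at the largest site allowed. This site is deterministic. So by (S1) and (a), the annealed probability is at most $C\exp(-cr2^{l/3})$. Sum over $j$ and $l$, and use (a) for $l=0$. This gives $P^u_{x,n}(\max_j\xi_j>5r)\le Ce^{-cr}$. The minimum is handled in the same way.

(c) The mean of $\log Z^{u,u}$ is $G'(u)$. By \eqref{eqn: EJS} and \eqref{eqn: G2},
\[
\E[(Z^{u,u})^\lambda]\le\E[(Z^{u,u+\lambda})^\lambda]+\E[(Z^{u-\lambda,u})^\lambda]\le Ce^{\lambda G'(u)},\qquad\E[(Z^{u+\lambda,u})^{-\lambda}]\le Ce^{-\lambda G'(u)}.
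\]
This bounds the upper tail of $\log Z^{u,u}-G'(u)$ and the lower tail of $\log Z^{u+\lambda,u}-G'(u)$.

To compare the two, let $l=\lceil c_1r\tau^{2/3}\rceil$. The fraction of $Z^{u+\lambda,u}$ carried by $\{t_1>l\}$ is at most the corresponding fraction of $Z^{u+\lambda,u+\lambda}$. By (a) at $u+\lambda$ and Markov's inequality, it is at most $1/2$ outside an event of probability $Ce^{-cr}$. In that case
\[
Z^{u+\lambda,u}\le2e^{\Sigma}Z^{u,u},\qquad\Sigma:=\sum_{i=1}^l\big(\log R^1_{i,0}(u+\lambda)-\log R^1_{i,0}(u)\big),
\]
because the summands are nonnegative. The Cauchy--Schwarz inequality gives $\E e^{\lambda\Sigma}\le e^{C\lambda^2l}$. So $\P(\Sigma>r\tau^{1/3}/2)\le Ce^{-cr}$ if $c_1$ is small, which finishes the proof.
\end{proof}

Stationary polymers with well separated parameters use essentially disjoint parts of the environment. Their fluctuations therefore average out.

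\begin{lemma}\label{lemma: average}
Let $a<u_0$, $n\ge K^{123}$, $\tau=n\kappa_a(u_0)$ and $x\in\Z$. For $|i|\le K^6$ put
\begin{equation}\label{eqn: ui}
u_i:=u_0+iK^8\tau^{-1/3},\qquad\zeta_i:=\floor{x-nv_a(u_i)}.
\end{equation}
Build the $Z^{u_i}$ from the same rows of type $a$ and from independent profiles $g_i$ of types $u_i$. Let
\[
H_i:=\ov{\log Z^{u_i}(x,n)-\log g_i(\zeta_i)}.
\]
Then for any set $\mathcal I$ of $K^3$ indices, it is likely that $\big|K^{-3}\sum_{i\in\mathcal I}H_i\big|\le C\tau^{1/3}/K$.
\end{lemma}

\begin{proof}
By \eqref{eqn: delta}, $|u_i-u_0|\le CK^{-27}(u_0-a)$, so $n\kappa_a\asymp\tau$ on the range of the $u_i$. Let $n'=n-\lceil nK^{-6}\rceil$ and $x_i=\floor{x-(n-n')v_a(u_i)}$. Define $H_i'$ like $H_i$, with $(x_i,n')$ in place of $(x,n)$. By (S1) and Lemma \ref{lemma: a priori}(c), it is likely that $|H_i-H_i'|\le\tau^{1/3}/K$.

Define $H_i''$ like $H_i'$, subtracting the same constant, but keeping only the paths with
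\[
|z_j-x+(n-j)v_a(u_i)|\le K\tau^{2/3}\qquad\text{for all }j\le n'.
\]
By Lemma \ref{lemma: a priori}(b) and Markov's inequality, it is likely that $|H_i'-H_i''|\le\log2$.

Since $v_a(u_i)\le C\tau^{2/3}$, the variable $H_i''$ depends only on $g_i$ and on the $X^j_l$ with $j\le n'$ and $|l-x+(n-j)v_a(u_i)|\le2K\tau^{2/3}$. These regions are disjoint, because for $i\ne i'$ and $j\le n'$,
\[
(n-j)\,|v_a(u_i)-v_a(u_{i'})|\ge cK^{-6}\tau\cdot K^8\tau^{-1/3}=cK^2\tau^{2/3}.
\]
So the $H_i''$ are independent. The law of their average is thus unchanged if we replace the pairs $(H_i',H_i'')$ by independent copies. For these copies, the $\tau^{-1/3}H_i'$ are independent and centered, with uniform exponential tails. By Bernstein's inequality their average exceeds $1/K$ in absolute value with probability at most $2e^{-cK}$. This proves the claim for the $H_i''$, and hence for the $H_i$.
\end{proof}

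\section{Comparison of two models}\label{sec: comparison}

\subsection{Coupling of polymer environments}\label{sec: coupling}

Let $a<b$ and $n,k\ge1$. Take $k$ rows $R^1,\dots,R^k$ of type $b$ and $n$ rows of type $a$, all independent. Let $\mathbf X_k$ be the product of the $n$ transfer matrices of type $a$. Using Lemma \ref{lemma: exchange}, move $R^k$ through these $n$ rows, then $R^{k-1}$, and so on. We obtain
\begin{equation}\label{eqn: intertwining}
\mathbf X_lT_{R^l}=T_{\wt R^l}\mathbf X_{l-1},\qquad1\le l\le k.
\end{equation}
Here each $\mathbf X_l$ is the product of the transfer matrices of $n$ independent rows of type $a$, and these rows are independent of $R^1,\dots,R^l$. For integers $x>y$ define
\[
\pp(z):=\mathbf X_0(x,z),\qquad\qq(z):=(T_{R^k}\cdots T_{R^1})(y,z),\qquad\rr(z):=\pp(z)/\qq(z)\quad(z\le y).
\]
Thus $\pp$ is a point-to-point partition function across $n$ rows of type $a$, and $\qq$ is one across $k$ rows of type $b$.

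\subsection{Turning points}

Call $z<y$ a \emph{descent} of $\rr$ if $\rr(z+1)<\rr(z)$.

\begin{proposition}\label{prop: turning}
Almost surely, $\rr$ is nonincreasing between any two of its descents.
\end{proposition}

Write $\sch(\phi)$ for the number of sign changes of a sequence $\phi$, ignoring zeros. We need the discrete form of Rolle's theorem.

\begin{lemma}\label{lemma: rolle}
Let $\phi\not\equiv0$ vanish for large arguments, let $c_i>0$, and let $\Psi(z)=\sum_{i\ge z}c_i\phi(i)$. Then $\sch(\Psi)\le\sch(\phi)$. If $\Psi(z)\to0$ as $z\to-\infty$, then $\sch(\Psi)\le\sch(\phi)-1$.
\end{lemma}

\begin{proof}
Suppose $\Psi$ alternates in sign at $i_0>\dots>i_s$. Then the sums of $c_i\phi(i)$ over $[i_0,\infty)$, $[i_1,i_0),\dots,[i_s,i_{s-1})$ alternate in sign. In the second case, the sum over $[z,i_s)$ with $z$ very negative gives one more alternation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: turning}]
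Regard $\pp$ and $\qq$ as row vectors. For $0\le l\le k$ put $\pp_l:=\pp\,T_{R^1}^{-1}\cdots T_{R^l}^{-1}$, and define $\qq_l$ likewise. With $\mathbf e_x$ the unit row vector at $x$, \eqref{eqn: intertwining} gives
\begin{equation}\label{eqn: pl}
\pp_l=\big(\mathbf e_xT_{\wt R^1}^{-1}\cdots T_{\wt R^l}^{-1}\big)\mathbf X_l,\qquad\qq_l=\mathbf e_yT_{R^k}\cdots T_{R^{l+1}}.
\end{equation}
The vector in parentheses has at most $l+1$ nonzero entries. By Lemma \ref{lemma: rolle}, multiplying on the right by a transfer matrix creates no sign changes. Hence
\begin{equation}\label{eqn: pk}
\sch(\pp_k)\le k.
\end{equation}

For $l<k$, the vector $\qq_l$ is positive on $(-\infty,y]$ and zero elsewhere. Set $\rr_l:=\pp_l/\qq_l$ on $(-\infty,y]$, and
\[
\dd_l(z):=\begin{cases}\rr_l(z+1)-\rr_l(z),&z<y,\\ \pp_l(z+1),&z\ge y.\end{cases}
\]
Note that $\dd_l(x-1)=\pp_l(x)\ne0$. We claim that
\begin{equation}\label{eqn: claim}
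\sch(\dd_{k-1})\le k+1,\qquad\sch(\dd_{l-1})\le\sch(\dd_l)-1\quad\text{for }1\le l<k.
\end{equation}
This gives $\sch(\dd_0)\le2$. Since $\dd_0(y)=\pp(y+1)>0$, a strict increase of $\rr$ between two descents would produce three sign changes. So the proposition follows from \eqref{eqn: claim}.

Fix $1\le l\le k$ and write $\pi=\pi_{R^l}$. Let $\PP(z)=\sum_{i\ge z}\pi(i)\pp_l(i)$ and $\QQ(z)=\sum_{i\ge z}\pi(i)\qq_l(i)$. By \eqref{eqn: transfer},
\begin{equation}\label{eqn: PQ}
\big(\pp_{l-1}(z),\qq_{l-1}(z)\big)=\frac{h(R^l_z)}{\pi(z)}\big(\PP(z),\QQ(z)\big).
\end{equation}

\emph{The case $l=k$.} Here $\QQ(z)=\pi(y)$ for $z\le y$. So $\dd_{k-1}(z)$ has the sign of $-\pp_k(z)$ for $z<y$, and the sign of $\PP(z+1)$ for $z\ge y$. On $(y,\infty)$, the sequence $\PP$ has no more sign changes than $\pp_k$ has there. Joining the two ranges adds at most one. Now \eqref{eqn: pk} gives the first part of \eqref{eqn: claim}.

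\emph{The case $l<k$.} Let $\DD(z):=\PP(z+1)-\rr_l(z)\QQ(z+1)$ for $z\le y$, and $\DD(z):=\PP(z+1)$ for $z\ge y$. The two definitions agree at $y$. For $z\le y$ we also have $\DD(z)=\PP(z)-\rr_l(z)\QQ(z)$. It follows that
\[
\DD(z)-\DD(z+1)=\begin{cases}\QQ(z+1)\,\dd_l(z),&z<y,\\ \pi(z+1)\,\dd_l(z),&z\ge y.\end{cases}
\]
Thus $\DD$ is a positively weighted tail sum of $\dd_l$. Moreover, $\dd_{l-1}$ has the same signs as $\DD$. For $z\ge y$ this is \eqref{eqn: PQ}, and for $z<y$,
\[
\dd_{l-1}(z)=\frac{\PP(z+1)}{\QQ(z+1)}-\frac{\PP(z)}{\QQ(z)}=\frac{\pi(z)\qq_l(z)}{\QQ(z)\QQ(z+1)}\,\DD(z).
\]

By Lemma \ref{lemma: rolle}, it remains to check that $\DD(z)\to0$ as $z\to-\infty$. In a product of a fixed positive number of transfer matrices of type $a$, the $(i,z)$ entry is $e^{|z|A'(a)+o(|z|)}$ for each fixed $i$. Indeed, by the strong law of large numbers all path weights have this form uniformly, and there are polynomially many paths. So \eqref{eqn: pl} shows that $|\pp_l(z)|$ and $|\pp_{l-1}(z)|$ are at most $e^{|z|A'(a)+o(|z|)}$. In the same way, $\qq_l(z)$ and $1/\pi(z)$ equal $e^{|z|A'(b)+o(|z|)}$, and $h(R^l_z)=e^{o(|z|)}$. Since $A'(a)<A'(b)$, the ratio $\rr_l(z)$ decays exponentially, and so does $\PP(z)$ by \eqref{eqn: PQ}. Finally $\QQ(z)=e^{o(|z|)}$. Hence $\DD(z)\to0$.
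\end{proof}

\subsection{Matching the two free energies}\label{sec: matching}

From now on $(a,u_0)$ is the model in the theorems. Thus $V_1=A''(u_0)$, $v=v_a(u_0)$ and $\tau:=\tau_n=n\kappa_a(u_0)$. We write $\ell=\ell_n$ and assume
\begin{equation}\label{eqn: parameters}
k=K^{123},\qquad n\ge k^{100},\qquad\eta=K^{-12}.
\end{equation}
By \eqref{eqn: delta} and continuity, we can choose $b\in(a,u_0)$ with $k\kappa_b(u_0)=\tau$. Then
\begin{equation}\label{eqn: b}
\delta:=u_0-b\asymp(k/\tau)^{1/3}=K^{41}\tau^{-1/3},\qquad kv_b(u_0)\asymp K^{41}\tau^{2/3}.
\end{equation}
We use the coupling of Section \ref{sec: coupling} with
\[
y:=x-d,\qquad d:=\floor{nv-kv_b(u_0)-\eta\ell}>0.
\]
The small offset $\eta\ell$ will give $\log\rr$ a downward drift, and hence two descents. Put
\[
\widehat\pp(z):=\log\pp(z)-(x-z)A'(u_0)+nB_a'(u_0),\qquad\widehat\qq(z):=\log\qq(z)-(y-z)A'(u_0)+kB_b'(u_0).
\]

\begin{proposition}\label{prop: comparison}
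For each $x\in\Z$ it is likely that
\[
|\widehat\pp(z)-\widehat\qq(z)|\le C\tau^{1/3}/K\qquad\text{for all $z$ with }|z-x+nv|\le K^7\ell.
\]
\end{proposition}

\begin{proof}
Let $M(u):=dA'(u)-nB_a'(u)+kB_b'(u)$, so that $\widehat\pp-\widehat\qq=\log\rr-M(u_0)$. We have $M'=A''\phi$, where $\phi(u):=d-nv_a(u)+kv_b(u)$. The choices of $d$ and $b$ give $\phi(u_0)=-\eta\ell+O(1)$ and $\phi'(u_0)=0$. For $|u-u_0|\le K^{14}\tau^{-1/3}$, \eqref{eqn: delta} and \eqref{eqn: b} give $|\phi''(u)|\le C\tau/\delta$. The Taylor remainder is therefore $O(K^{28-41}\tau^{2/3})$, and in this range
\begin{equation}\label{eqn: phi}
-M'(u)\asymp-\phi(u)\asymp K^{-12}\tau^{2/3}.
\end{equation}
With $u_i$ as in \eqref{eqn: ui}, it follows that
\begin{equation}\label{eqn: M}
M(u_i)-M(u_{i'})\asymp(i'-i)K^{-4}\tau^{1/3}\qquad\text{for }-K^6\le i<i'\le K^6.
\end{equation}

Let $g_i$ be profiles of types $u_i$, independent of each other and of all the rows. Define
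\[
\Delta_i:=\log\sum_zg_i(z)\pp(z)-\log\sum_zg_i(z)\qq(z).
\]
This is a difference of two stationary free energies, and $\E\Delta_i=M(u_i)$ by (S2). Lemma \ref{lemma: average} applies to both $(a,n,x)$ and $(b,k,y)$, with the same $\tau$ and the same $u_i$. Marking the two cases by superscripts, we have
\[
\Delta_i-M(u_i)=H_i^a-H_i^b+\ov{\log g_i(\zeta_i^a)-\log g_i(\zeta_i^b)}.
\]
Here $\zeta_i^a-\zeta_i^b=\phi(u_i)+O(1)$. By \eqref{eqn: phi} and Bernstein's inequality, the last term is likely to be at most $\tau^{1/3}/K$ in absolute value. By Lemma \ref{lemma: a priori}(c), Lemma \ref{lemma: average} and \eqref{eqn: M}, it is therefore likely that
\begin{gather}
|\Delta_i-M(u_i)|\le K\tau^{1/3}\qquad\text{for all }|i|\le K^6,\label{eqn: single}\\
\Big|K^{-3}\sum_{i=1}^{K^3}\Delta_{\pm i}-M(u_0)\Big|\le C\tau^{1/3}/K\qquad\text{for both signs.}\label{eqn: mean}
\end{gather}

Let $I_i:=\{z:|z-\zeta_i^a|\le K\tau^{2/3}\}$. Since $\zeta^a_{i+1}-\zeta^a_i\asymp K^8\tau^{2/3}$, these intervals are disjoint and ordered from left to right. The sites in the statement lie between $I_{-1}$ and $I_1$. By \eqref{eqn: b}, all the $I_i$ lie to the left of $y$. By Lemma \ref{lemma: a priori}(a), it is likely that $I_i$ carries at least half of each of the two sums in $\Delta_i$. In that case
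\begin{equation}\label{eqn: sandwich}
\min_{I_i}\log\rr-\log2\le\Delta_i\le\max_{I_i}\log\rr+\log2.
\end{equation}

Assume that all these likely events occur. By \eqref{eqn: M} and \eqref{eqn: single},
\[
\Delta_{-K^6}-\Delta_{-K^3-1}\ge(cK^2-2K)\tau^{1/3}>2\log2.
\]
By \eqref{eqn: sandwich}, $\rr$ has a descent to the left of $I_{-K^3}$. Comparing $\Delta_{K^3+1}$ with $\Delta_{K^6}$ gives a descent to the right of $I_{K^3}$. By Proposition \ref{prop: turning}, $\rr$ is nonincreasing on an interval containing $I_{-K^3},\dots,I_{K^3}$. So for $z$ between $I_{-1}$ and $I_1$ and $1\le i\le K^3$, \eqref{eqn: sandwich} yields
\[
\Delta_i-\log2\le\log\rr(z)\le\Delta_{-i}+\log2.
\]
Average over $i$ and apply \eqref{eqn: mean}.
\end{proof}

\section{Asymptotics for the central moments}\label{sec: asymptotics}

\begin{proposition}\label{prop: brownian}
Assume \eqref{eqn: parameters}. There is a coupling of $n$ rows of type $a$ with $W_1,\dots,W_k$ such that, for each $x\in\Z$, the following is likely. For all $z\in\Z$ and $s,s'\in[-K^6,K^6]$ with $|z-\ell s|\le2$ and $|x-nv-\ell s'|\le2$,
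\[
\big|\tau^{-1/3}F(z,0;x,n)-\cB_k(s,0;s'+\eta,1)\big|\le C/K.
\]
\end{proposition}

\begin{proof}
Use the rows of $\mathbf X_0$, so that $F(z,0;x,n)=\widehat\pp(z)$. By Proposition \ref{prop: comparison}, it suffices to approximate $\widehat\qq(z)$. Let $\delta_0=(k/\tau)^{1/3}\le Cn^{-0.33}$. By \eqref{eqn: delta}, $\delta=\delta_0(1+O(\delta))$. Assign to the site $i$ the time $t(i)=V_1\delta_0^2\,i$. Then $|y|,|z|\le n$ and
\begin{equation}\label{eqn: times}
t(z)=2k^{2/3}s+O(k\delta),\qquad t(y)=k+2k^{2/3}(s'+\eta)+O(k\delta).
\end{equation}
Both times lie in $[-2k,2k]$, and the errors are less than $n^{-3/10}$.

Apply \eqref{eqn: KMT} to the two halves of each row $R^l$, and use Brownian scaling. We obtain independent $W_l$ for which the following bounds are likely, for all $l\le k$ and $|i|\le n$:
\[
\Big|\log\pi_{R^l}(i)-iA'(b)-\sqrt{A''(b)/V_1}\;\delta_0^{-1}W_l(t(i))\Big|\le n^{1/10},\qquad|\log h(R^l_i)|\le n^{1/10}.
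\]
It is also likely that on $[-2k,2k]$ each $|W_l|$ is at most $n^{1/10}$, and each $W_l$ oscillates by at most $n^{-1/10}$ on intervals of length $n^{-3/10}$.

The sum $\qq(z)$ has at most $(2n+1)^k$ terms, so its logarithm is within $Ck\log n$ of the logarithm of the largest. Also $A''(b)/V_1=1+O(\delta)$. Hence
\[
\delta_0\big(\log\qq(z)-(y-z)A'(b)\big)=L\big(2k^{2/3}s,0;k+2k^{2/3}(s'+\eta),k\big)+O(kn^{-1/10}).
\]
Next, $A'(u_0)-A'(b)=V_1\delta_0(1+O(\delta))$. So \eqref{eqn: delta} and \eqref{eqn: times} give
\[
\delta_0\big((y-z)(A'(u_0)-A'(b))-kB_b'(u_0)\big)=2k+2k^{2/3}(s'+\eta-s)+O(k\delta).
\]
Subtract the second identity from the first and multiply by $k^{-1/3}$. The result is $\tau^{-1/3}\widehat\qq(z)=\cB_k(s,0;s'+\eta,1)+O(1/K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: landscape}(i)]
Let $\cP_K(s):=\cB_{K^{123}}(s,0;K^{-12},1)$. Given $K'\ge K$, apply Proposition \ref{prop: brownian} to both $K$ and $K'$, with the same large $n$ and with $x=\floor{nv}$. Gluing the two couplings along the polymer environment gives
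\[
\P\Big(\sup_{|s|\le K^6}|\cP_K(s)-\cP_{K'}(s)|>C/K\Big)\le Ce^{-cK}.
\]
Let $K'\to\infty$. By (D1), $\cP_{K'}\to\cP$ in law in $C[-K^6,K^6]$, so these couplings are tight. The event above is open, so a limit point couples $\cP_K$ with $\cP$ and satisfies the same bound.

Now, given a large $n$, take $K=\floor{n^{1/12300}}$ and glue once more with Proposition \ref{prop: brownian}. It is then likely that
\begin{equation}\label{eqn: airy}
\sup_{|s|\le K^6}|\cL_n(s,0;0,1)-\cP(s)|\le C/K.
\end{equation}
This suffices, because $c_*<1/12300$.
\end{proof}

For the rest of this section $K=\floor{n^{1/12300}}$. Define the rescaled exit point
\[
S_n:=(z_0-m+\floor{nv})/\ell_n.
\]
By (S1), its law under $P^{u_0}_{m,n}$ does not depend on $m$.

\begin{lemma}\label{lemma: stationary}
Let $w$ be bounded and $m=nv+\ell w+O(n^{1/3})$. Put $Y(s):=\cP(s)+\sqrt2\,W(w+s)$. The environment and the path can be coupled with $(\cP,W)$ so that it is likely that
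\[
\big|\tau^{-1/3}\,\ov{\log Z_{m,n}}-\chi_w\big|\le C/K\qquad\text{and}\qquad Y(S_n)\ge\chi_w-C/K.
\]
\end{lemma}

\begin{proof}
By (S2), $Z_{m,n}=\sum_zg(z)Z(z,0;m,n)$. Let $z(s):=m-\floor{nv}+\floor{\ell s}$, which equals $\ell(w+s)+O(n^{1/3})$. Couple the rows with $\cP$ by a translate of \eqref{eqn: airy}. Independently, couple $\log g$ with $W$ by \eqref{eqn: KMT} and Brownian scaling, noting that $V_1\ell=2\tau^{2/3}$. Using the modulus of continuity of $W$, it is likely that for all $|s|\le K$,
\begin{equation}\label{eqn: terms}
\log\big(g(z(s))\,Z(z(s),0;m,n)\big)=\E[\log Z_{m,n}]+\tau^{1/3}\big(Y(s)+O(1/K)\big).
\end{equation}

By (D2), $|Y(s)+s^2|\le\Theta(1+|s|)$ for all $s$, where $\Theta\ge1$ has an exponential tail. So the maximizers of $Y$ are $O(\Theta)$, and
\begin{equation}\label{eqn: chi}
|\chi_w|\le C\Theta^2.
\end{equation}
In particular, it is likely that $Y$ attains its maximum in $[-K,K]$. By Lemma \ref{lemma: a priori}(a), it is likely that $|S_n|\le K$, and that the sites $z(s)$ with $|s|\le K$ carry at least half of $Z_{m,n}$. There are at most $n$ such sites, so \eqref{eqn: terms} gives the first bound.

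If $C_1$ is large, \eqref{eqn: terms} also shows that each site $z(s)$ with $|s|\le K$ and $Y(s)<\chi_w-C_1/K$ has quenched probability at most $\exp(-\tau^{1/3}/K)$. Summing over these sites gives the second bound.
\end{proof}

\begin{lemma}\label{lemma: exit}
The L\'evy distance between the laws of $S_n$ and $\Xi$ is at most $CK^{-1/2}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma: stationary} with $m=\floor{nv}$ and $w=0$. For any $s\in\R$,
\[
P^{u_0}_{m,n}(S_n\ge s)\le\P\Big(\max_{[s,\infty)}Y\ge\max_\R Y-C_1/K\Big)+Ce^{-cK}.
\]
Let $\varphi$ equal $0$ on $(-\infty,s-1/K]$, equal $2C_1/K$ on $[s,\infty)$, and be linear in between. On the event on the right, every maximizer of $Y+\varphi$ exceeds $s-1/K$. Since $\int(\varphi')^2\le C/K$, the Cameron--Martin theorem shows that the laws of $Y+\varphi-\varphi(0)$ and $Y$ are within $CK^{-1/2}$ in total variation. Thus
\[
P^{u_0}_{m,n}(S_n\ge s)\le\P(\Xi\ge s-1/K)+CK^{-1/2}.
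\]
The event $\{S_n\le s\}$ is treated symmetrically.
\end{proof}

\subsection{Finishing the argument}

Under \eqref{eqn: direction} we have
\begin{equation}\label{eqn: scales}
\tau=\sigma^3N\big(1+O(N^{-1/3})\big),\qquad m=nv+\ell w+O(N^{1/3}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm: coupling}]
Apply Lemma \ref{lemma: stationary}. By \eqref{eqn: chi}, it is likely that $|\chi_w|\le K^2$. So replacing $\tau^{1/3}$ by $\sigma N^{1/3}$ adds an error $O(K^2N^{-1/3})$, which is $O(1/K)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: moments}]
By (S1) and (S2), $\ov{\log Z_{m,n}}$ is the sum of two centered i.i.d.\ sums of length $O(N)$. So its moments grow at most polynomially in $N$. By \eqref{eqn: chi}, the moments of $\chi_w$ are bounded. The Cauchy--Schwarz inequality now shows that the exceptional event in Theorem \ref{thm: coupling} contributes less than any power of $N$ to the moments of either variable. Off that event the two variables differ by at most $N^{-c_*}$. This proves \eqref{eqn: main 1} and its signed version.

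Next, (S2) and \eqref{eqn: scales} give $t_1/\ell=(w+S_n)_++O(N^{-1/3})$. For $t_2$, let $s\ge0$ and $j=\floor{s\ell/v}$. The event $\{vt_2/\ell>s\}$ equals $\{t_2>j\}$, and is empty if $j\ge n$. If $j<n$, then (S1) and (S2) give
\[
P_{m,n}(t_2>j)=P^{u_0}_{m,n-j}(z_0\le0)=P^{u_0}_{m,n-j}\Big(S_{n-j}\le-\frac{m-\floor{(n-j)v}}{\ell_{n-j}}\Big).
\]
By Lemma \ref{lemma: a priori}(a) and $\ell_{n-j}\le\ell$, both $t_1/\ell$ and $vt_2/\ell$ have exponential tails, uniformly in $N$. So does $\Xi$, by (D2). For $s\le\log^2N$, the fraction above equals $w+s+O(N^{-1/4})$, and $n-j\ge n/2$.

By Lemma \ref{lemma: exit}, the laws of $t_1/\ell$ and $vt_2/\ell$ are therefore within L\'evy distance $CK^{-1/2}\le CN^{-2c_*}$ of those of $(w+\Xi)_+$ and $(w+\Xi)_-$. Integrate the tail probabilities against $ps^{p-1}\,ds$, cutting the integral at $\log^2N$. The $p$th moments then differ by $O(\epsilon_N)$. Since $\ell=2\tau^{2/3}/V_1$ and $\ell/v=2\tau^{2/3}/V_2$, \eqref{eqn: scales} gives \eqref{eqn: main 2} and \eqref{eqn: main 3}.
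\end{proof}

\appendix
\section{Proof of Theorem \ref{thm: landscape}(ii)}

Fix a compact subset $\mathcal C$ of $\{t<t'\}$ and a compact neighbourhood $\mathcal C'$ of it in $\{t<t'\}$. Let $K=\floor{n^{1/13000}}$ and $n_1=\floor{n/K}$, and define $k$ and $\eta$ as in \eqref{eqn: parameters}. Then $n_1\ge k^{100}$. Replacing $n$ by $Kn_1$ multiplies the arguments and values of $\cL_n$ by factors tending to $1$, so we assume $n=Kn_1$. Since $n\le K^C$, we may take union bounds of likely events over all relevant lattice points.

\emph{Step 1: blocks.} Divide the rows into blocks of $n_1$. Apply Proposition \ref{prop: brownian} independently in each block, and stack the resulting Brownian motions after suitable time translations. It is then likely that for all $|i|\le CK$ and $|s|,|s'|\le K^6$,
\begin{equation}\label{eqn: blocks}
\cL_{n_1}(s,i;s',i+1)=\cB_k\big(s+i\eta,i;s'+(i+1)\eta,i+1\big)+O(1/K).
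\end{equation}

\emph{Step 2: localization.} Let the endpoints $(z,j)$ and $(x,j')$ correspond to a point of $\mathcal C'$. Consider the stationary polymer ending at $(x,j')$, with a profile of type $u_0+K\tau_n^{-1/3}$ on level $j$. Its characteristic line meets level $j$ to the right of $z$, at a distance of order $K\ell_n$. By Lemma \ref{lemma: a priori}, it is likely that its quenched law gives mass at least $1/2$ to $\{z_j\ge z\}$, and mass at most $1/8$ to $\{\max_l(z_l-vl)>K^2\ell_n\}$.

Given $z_j$, this polymer is a point-to-point polymer. By (S3), the point-to-point polymer from $(z,j)$ thus gives the second event mass at most $1/4$. The same argument applies on the left. So it is likely that at least half of $Z(z,j;x,j')$ comes from paths with $|z_l-vl|\le K^2\ell_n\le K^3\ell_{n_1}$ for all $l$.

For the Brownian model, choose $t_*$ so that all times in $\mathcal C'$ lie in $(-t_*,t_*)$. Consider the maximizing paths for $\cB_{Kk}(s,-t_*;s,t_*)$ with $s=\pm K$. By (D3) and translation invariance, with probability tending to one they stay within $K/2$ of $\pm K$. Each point of $\mathcal C'$ then has a maximizing path between these two, because an excursion across one of them can be replaced by a segment of it.

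\emph{Step 3: times in $K^{-1}\Z$.} Over consecutive blocks, $Z$ composes by sums of products and $\cB_k$ by maxima of sums. By Step 2, the intermediate points may be restricted to the range of \eqref{eqn: blocks}. Replacing the restricted sum by its largest term changes $\log Z$ by $O(K\log n)$. Now add \eqref{eqn: blocks} over $O(K)$ blocks and divide by $K^{1/3}$. With probability tending to one,
\[
\cL_n(s,t;s',t')=\cB_{Kk}\big(s+K^{1/3}\eta t,\,t;\,s'+K^{1/3}\eta t',\,t'\big)+O(K^{-1/3})
\]
at all points of $\mathcal C'$ with $t,t'\in K^{-1}\Z$. By (D1), there is a coupling in which $\cL_n-\cL\to0$ in probability, uniformly over these points.

\emph{Step 4: other times.} Suppose $n_1\le j'-j\le2n_1$ and $|x-z-v(j'-j)|\le1$. By Theorem \ref{thm: landscape}(i) and (D2),
\[
|F(z,j;x,j')|\le K^{1/6}\tau_{n_1}^{1/3}=K^{-1/6}\tau_n^{1/3}
\]
outside an event of probability $C\exp(-n^c)$. With probability tending to one, this holds for all relevant endpoints at once. For each $t$ choose $t^-<t<t^+$ in $K^{-1}\Z$, each at a distance between $1/K$ and $2/K$ from $t$. Since $F$ is superadditive, on $\mathcal C$ we have
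\[
\cL_n\big(s,t^+;s',(t')^-\big)-2K^{-1/6}\le\cL_n(s,t;s',t')\le\cL_n\big(s,t^-;s',(t')^+\big)+2K^{-1/6}.
\]
Step 3 and the uniform continuity of $\cL$ on $\mathcal C'$ complete the proof. \qed

\end{document}
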